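\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[title]{appendix}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{Almost every flow in genus two is Morse--Smale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Morse--Smale vector fields are open and dense on every closed orientable surface. On the torus they are not typical in the sense of measure, because quasiperiodic motion persists with positive probability. It is expected that nothing similar happens in higher genus. We prove this in genus two: Morse--Smale fields are prevalent in the $C^r$ topology, $2\le r\le\infty$, and they occupy a set of full measure in a generic finite-parameter family.

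This follows from a statement about a single vector field with nondegenerate zeros on a Riemann surface of genus two. Turning the field through almost any constant angle makes it Morse--Smale, unless its zeros are two saddles interchanged by the hyperelliptic involution. The proof makes the angle complex and studies the boundary values of the resulting holomorphic disc in Teichm\"uller space.
\end{abstract}

\section{Introduction and Results}

\subsection{Background}
A vector field on a closed surface is \emph{Morse--Smale} if it has finitely many zeros and closed orbits, all hyperbolic, if every $\alpha$- and $\omega$-limit set is one of them, and if there are no saddle connections. Peixoto~\cite{Pe} proved that such fields are open and dense when the surface is orientable.

An open dense set need not have full measure. Arnold~\cite{Ar} and Herman~\cite{He} showed that in families of smooth circle diffeomorphisms with varying rotation number, this number is irrational on a set of positive measure. Thus Peixoto's theorem has no measure-theoretic counterpart on the torus. Singularities can change the answer. The irrational parameters have measure zero for the Cherry flows and maps with a flat spot studied by Boyd~\cite{Bo} and Veerman~\cite{Ve}, and for critical circle maps by a theorem of \'Swi\k{a}tek~\cite{Sw}.

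In higher genus every flow has singularities, and the first return maps are generalized interval exchanges. Marmi, Moussa and Yoccoz~\cite[\S1.2, Problem~5]{MMY} asked whether a generic family of such maps has irrational rotation number with positive probability, and considered this unlikely in higher genus. Ghazouani~\cite{Gh} conjectured that almost every transversely affine foliation is Morse--Smale. For flows, the question belongs to Palis' program~\cite{Pa} of describing the dynamics for almost every parameter in a generic family.

The closest results concern genus two. Boulanger, Fougeron and Ghazouani~\cite{BFG} and Bowman and Sanderson~\cite{BS} analyzed particular families of transversely affine foliations. Ghazouani and Ulcigrai~\cite{GU} proved a rigidity theorem for minimal foliations with typical rotation number. We know of no published result on the probability of Morse--Smale dynamics for general smooth flows in any genus greater than one.

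\subsection{Subject of this paper}
We settle the question for flows in genus two. Throughout, $S$ is a closed connected oriented surface of genus $g\ge2$, with a Riemannian metric and its area form $\omega$. We study straight lines in the space of vector fields along which the field turns in one direction, as in Duff's rotated families~\cite{Du}.

\begin{definition}[Monotone pencil]\label{d:pencil}
Let $X,Y$ be $C^2$ vector fields on $S$ that vanish on a finite set $Z$. The family $X_t=X+tY$, $t\in\R$, is a \emph{monotone pencil} if for some $c>0$
\begin{equation}\label{e:monotone}
 \omega(X,Y)\ge c\,\dist(\cdot,Z)^2 .
\end{equation}
\end{definition}

For $\tau=t+ib$ in the upper half-plane $\HH$, declare $X_t$ and $bY$ to be an orthonormal frame on $S\setminus Z$. This conformal structure makes $S$ a closed Riemann surface (Section~\ref{s:complex}), which we denote by $S_\tau$.

In the basic example $X$ is a field with nondegenerate zeros on a Riemann surface $(S,J)$, and $Y=JX$. Up to a constant factor, $X_t$ is then $X$ turned through the angle $\arctan t$, and $S_i=(S,J)$.

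\subsection{Main results}
Let $\mathfrak X^r$ be the space of $C^r$ vector fields on $S$. Following~\cite{HSY}, a Borel set $A\subset\mathfrak X^r$ is \emph{shy} if some compactly supported probability measure gives zero mass to every translate of $A$. The complement of a shy set is \emph{prevalent}.

\begin{theorem}\label{t:main}
Let $S$ have genus two and let $2\le r\le\infty$, with $r$ an integer or $\infty$.
\begin{enumerate}
\item Morse--Smale fields are prevalent in $\mathfrak X^r$.
\item For every $k\ge1$ there is a residual set of $C^r$ families $(W_a)$, $a\in[0,1]^k$, of vector fields on $S$ for which $W_a$ is Morse--Smale for Lebesgue almost every $a$.
\end{enumerate}
\end{theorem}

We deduce this from a statement in which the exceptions are explicit.

\begin{theorem}\label{t:pencil}
Let $X_t$ be a monotone pencil on a surface of genus two. Suppose that $X_t$ fails to be Morse--Smale for a set of $t$ of positive measure. Then $Z$ consists of two saddles, and for every $\tau\in\HH$ they are interchanged by the hyperelliptic involution of $S_\tau$.
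\end{theorem}

No assumption is made on the eigenvalues at the saddles. For $Y=JX$ the condition at $\tau=i$ involves only the given Riemann surface and the position of the zeros.

The exception is necessary. Any two distinct points interchanged by the involution are the zeros of a holomorphic $1$-form $\eta$. If $X$ is dual to $\operatorname{Re}\eta$ in a conformal metric, then all the fields $X+tJX$ preserve area, so none of them is Morse--Smale.

We do not settle the case $g\ge3$. Remark~\ref{r:higher} explains what is missing.

\subsection{Holomorphic discs with pinched laminations}
We now describe the mechanism behind Theorem~\ref{t:pencil}. As $b\to0$, the surface $S_{t+ib}$ is compressed along the orbits of $X_t$. For almost every $t$, nontrivial recurrence of $X_t$ produces a measured lamination whose hyperbolic length tends to zero. Since $S_\tau$ depends holomorphically on $\tau$, such laminations are strongly constrained.

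For a nonempty finite set $P\subset S$, let $\T_P$ be the Teichm\"uller space of $S\setminus P$. Measured laminations on $S\setminus P$ are assumed to have compact support. We write $\ell_R(\lambda)$ for the hyperbolic length of $\lambda$ on $R\in\T_P$, and $i(\cdot,\cdot)$ for the geometric intersection number. A lamination $\lambda$ is \emph{filling} if $i(\lambda,c)>0$ for every essential non-peripheral simple closed curve $c$. In that case, every nonzero measured lamination $\lambda'$ with $i(\lambda,\lambda')=0$ has the same support as $\lambda$.

\begin{definition}
Let $\Phi:\HH\to\T_P$ be holomorphic. A nonzero measured lamination $\lambda$ is \emph{pinched at} $t\in\R$ if $\ell_{\Phi(t+i/j)}(\lambda)\to0$ as the integer $j$ tends to infinity.
\end{definition}

\begin{theorem}\label{t:disc}
Let $\Phi:\HH\to\T_P$ be holomorphic. For almost every $t\in\R$, every lamination $\lambda$ pinched at $t$ has the following properties.
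\begin{enumerate}
\item $\lambda$ is filling.
\item Every orientation preserving mapping class of $S\setminus P$ that preserves $\supp\lambda$ fixes $\Phi(\tau)$ for all $\tau\in\HH$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:disc} adapts two known arguments. Shiga~\cite{Sh} showed that almost every boundary value of a holomorphic disc has no accidental parabolics. Miyachi~\cite{Mi} combined this with the ending lamination theorem to prove a uniqueness theorem for holomorphic discs. We give the proof in Section~\ref{s:disc}. Making the parameter complex is the higher genus analogue of Arnold's complex rotation number, whose boundary values were studied by Buff and Goncharuk~\cite{BG}.

\section{The real pencil}\label{s:real}
Fix a monotone pencil. Both $|X|$ and $|Y|$ are $O(\dist(\cdot,Z))$, and
\begin{equation}\label{e:sign}
 \omega(X_t,Y)=\omega(X,Y),\qquad \omega(X_{t},X_{t'})=(t'-t)\,\omega(X,Y).
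\end{equation}
By~\eqref{e:monotone}, $|X_t|$ and $|Y|$ are therefore comparable to $\dist(\cdot,Z)$, and the angle between these fields is bounded away from $0$ and $\pi$. The bounds are uniform for bounded $t$. In particular, $Z$ is the zero set of every $X_t$, and all zeros are nondegenerate.

Call an ergodic invariant probability measure of a flow \emph{aperiodic} if it gives zero mass to every orbit, fixed points included. A field can have nontrivial recurrence without having such a measure, because orbits may spend almost all their time near saddles. The next proposition shows that this is exceptional.

\begin{proposition}\label{p:real}
For almost every $t$ the following holds.
\begin{enumerate}
\item All zeros and closed orbits of $X_t$ are hyperbolic, and there are no saddle connections.
\item Either $X_t$ is Morse--Smale, or it has an aperiodic measure.
\end{enumerate}
\end{proposition}

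\noindent The first part is standard and is checked in Appendix~\ref{a:KS}. The second is proved in Section~\ref{s:measure}.

\section{From a pencil of flows to a holomorphic disc}

\subsection{Complex values of the parameter}\label{s:complex}
Let $z$ be a local conformal coordinate for the fixed metric, and regard $X$ and $Y$ as complex numbers in this coordinate. By Section~\ref{s:real}, the function $w=-X/Y$ takes values in a compact subset of $\HH$. Holomorphic functions on $S_\tau$ are those annihilated by the complex vector field $X+\tau Y$. So the Beltrami coefficient of $S_\tau$ is
\[
 \kappa_\tau=-\frac{X+\tau Y}{\overline X+\tau\overline Y}
 =-\frac{Y}{\overline Y}\cdot\frac{\tau-w}{\tau-\overline w}.
\]
Thus $\tau\mapsto\kappa_\tau$ is a holomorphic map from $\HH$ to the open unit ball of $L^\infty$. By the measurable Riemann mapping theorem, $S_\tau$ is a closed Riemann surface. For every finite $P\supset Z$ we obtain a holomorphic map
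\[
 \Phi_P:\HH\to\T_P,\qquad \Phi_P(\tau)=S_\tau\setminus P .
\]

\subsection{Aperiodic measures and pinching}
\begin{proposition}\label{p:pinch}
Let $m$ be an aperiodic measure of $X_t$. Let $P\supset Z$ be a finite set such that $P\setminus Z$ is disjoint from $\supp m$. Then $\Phi_P$ has a lamination $\lambda$ pinched at $t$.

Moreover, $\lambda=\lim\gamma_k/T_k$, where $T_k\to\infty$ and $\gamma_k$ is a simple closed curve made of an orbit segment in $\supp m$ and a transversal arc. These arcs shrink to a point of $\supp m\setminus Z$.
\end{proposition}

\noindent The proof is given in Section~\ref{s:pinch}. We first derive the main results from Theorem~\ref{t:disc} and the two propositions.

\subsection{Proof of Theorem~\ref{t:pencil}}
Choose a countable dense set $D\subset S\setminus Z$. Apply Theorem~\ref{t:disc} to $\Phi_Z$ and to all the maps $\Phi_{Z\cup\{p,q\}}$ with $p,q\in D$. By hypothesis there is a parameter $t$ for which all these conclusions hold, Proposition~\ref{p:real} holds, and $X_t$ is not Morse--Smale. Let $m$ be an aperiodic measure of $X_t$.

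\medskip\noindent\textbf{1. The measure has full support.}
Otherwise there is a closed disc $\Delta$ disjoint from $Z\cup\supp m$. Choose distinct points $p,q\in D$ in its interior and put $P=Z\cup\{p,q\}$. The curve $\partial\Delta$ is essential and non-peripheral in $S\setminus P$. The curves $\gamma_k$ of Proposition~\ref{p:pinch} miss $\Delta$ for large $k$, so $i(\lambda,\partial\Delta)=0$. This contradicts part~1 of Theorem~\ref{t:disc}.

\medskip\noindent\textbf{2. A flat model of the flow.}
Recurrent points are now dense, so there are no sinks, sources or hyperbolic closed orbits. By the Poincar\'e--Hopf theorem, $Z$ consists of two saddles. In flow boxes $m$ is the product of time with a holonomy invariant transverse measure $\mu$. This measure has no atoms and is positive on every transversal arc. The orbits and $\mu$ therefore form an oriented measured foliation $\mathcal F$ without saddle connections.

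Such a foliation is the vertical foliation of a translation structure on $S$; we recall the standard construction. Take a closed transversal $\Gamma$. The first return map to $\Gamma$ is defined except at the last points where the stable separatrices cross $\Gamma$ (see~\cite[Ch.~4]{PM} and~\cite{FLP}). In the coordinate given by $\mu$ it is an interval exchange. Gluing the top of the flat cylinder $\Gamma\times[0,1]$ to its bottom by this exchange gives a surface homeomorphic to $S$. The orbits become vertical lines, and the saddles become cone points of angle $4\pi$.

So there are a complex structure on $S$ and a holomorphic $1$-form $\eta$ with vertical foliation $\mathcal F$ and with simple zeros at $Z$. Let $\sigma$ be the hyperelliptic involution of this auxiliary structure. We have $\sigma^*\eta=-\eta$, so $\sigma$ preserves $\mathcal F$ as an unoriented measured foliation. In genus two the zeros of $\eta$ form one fibre of the hyperelliptic projection, so $\sigma$ interchanges the two points of $Z$.

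\medskip\noindent\textbf{3. The symmetry passes to every $S_\tau$.}
Apply Proposition~\ref{p:pinch} with $P=Z$. The number $i(\gamma_k,\mathcal F)$ is at most the $\mu$-measure of the transversal arc of $\gamma_k$, which is bounded. Hence $i(\lambda,\mathcal F)=0$. Since $\lambda$ is filling, it has the same support as the measured lamination on $S\setminus Z$ that corresponds to $\mathcal F$. Thus the mapping class of $\sigma$ preserves $\supp\lambda$.

By part~2 of Theorem~\ref{t:disc}, this class fixes $\Phi_Z(\tau)$ for every $\tau$. In other words, $\sigma$ is isotopic relative to $Z$ to a conformal automorphism of $S_\tau$. This automorphism interchanges the saddles and acts as $-1$ on $H_1(S)$. Conformal automorphisms act faithfully on homology, so it is the hyperelliptic involution of $S_\tau$. \qed

\begin{remark}\label{r:higher}
Step~1 and the construction of the flat model work in every genus. Genus two is needed for the symmetry $\sigma$. For $g\ge3$ we expect the conclusion of Theorem~\ref{t:pencil} to be that $Z$ is a canonical divisor of $S_\tau$, but we have no proof.
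\end{remark}

\subsection{Proof of Theorem~\ref{t:main}}
Let $A\subset\mathfrak X^r$ be the closed set of fields that are not Morse--Smale. A countable union of shy sets is shy~\cite{HSY}. The fields with a degenerate zero form a shy set: apply Sard's theorem, using a finite-dimensional space of smooth fields that span every tangent plane. Since $\mathfrak X^r$ is separable, it remains to show that each $X_0$ with nondegenerate zeros has a neighborhood $\mathcal U$ for which $A\cap\mathcal U$ is shy.

\medskip\noindent\textbf{Pencils through nearby fields.}
Let $Z_0$ be the zero set of $X_0$ and let $n=\#Z_0$. Choose a smooth complex structure $J$ such that, if $n=2$, its hyperelliptic involution does not interchange the points of $Z_0$. This can be done by transporting any complex structure by a suitable diffeomorphism.

Let $V_0$ be a $2n$-dimensional space of smooth fields, supported near $Z_0$, such that evaluation at $Z$ is an isomorphism for all $n$-tuples $Z$ close to $Z_0$. For any field $W$, denote by $W^Z$ the unique element of $W+V_0$ that vanishes on $Z$. For small $\eps>0$ choose a smooth field $Y$ with $\|Y-JX_0\|_{C^1}<\eps$; then $Y\notin V_0$. Put
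\[
 \mathcal U=\{X\in\mathfrak X^r:\|X-X_0\|_{C^1}<\eps\}.
\]

A field $X\in\mathcal U$ has $n$ zeros, forming a tuple $Z$ that is $O(\eps)$-close to $Z_0$. The field $Y^Z-JX$ vanishes on $Z$ and has $C^1$ norm $O(\eps)$, so $|Y^Z-JX|\le O(\eps)|X|$ pointwise. Hence $X+tY^Z$ is a monotone pencil, and the identity map from $(S,J)$ to its surface $S_i$ is $(1+O(\eps))$-quasiconformal.

The condition that the hyperelliptic involution interchange two marked points is closed in Teichm\"uller space. So for small $\eps$, Theorem~\ref{t:pencil} shows that almost every member of each of these pencils is Morse--Smale.

\medskip\noindent\textbf{Prevalence.}
Put $V=V_0\oplus\R Y$ and take any $W\in\mathfrak X^r$. The map
\[
 (Z,t)\mapsto W^Z+tY^Z\in W+V
\]
is a $C^1$ map between manifolds of dimension $2n+1$, and its image contains $\mathcal U\cap(W+V)$. The preimage of $A\cap\mathcal U$ is a Borel set that meets every line $\{Z\}\times\R$ in a null set. So this preimage is null, and so is its image. Lebesgue measure on a ball of $V$ thus shows that $A\cap\mathcal U$ is shy. This proves part~1.

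\medskip\noindent\textbf{Generic families.}
Consider the families whose Morse--Smale parameters have measure greater than $1-1/j$. They form an open set, because the Morse--Smale property is open. Let $\nu$ be a probability measure vanishing on all translates of $A$. After restricting, normalizing and translating $\nu$, we may assume that it is supported in any given neighborhood of $0$. By Fubini's theorem, for any family $(W_a)$ and $\nu$-almost every $U$, the field $W_a+U$ is Morse--Smale for almost every $a$. So our open sets are dense, and their intersection over $j$ gives part~2. \qed

\section{Boundary values of holomorphic discs}\label{s:disc}
In this section we prove Theorem~\ref{t:disc}. Fix $R_0\in\T_P$. For $R\in\T_P$ let
\[
 \rho_R:\pi_1(S\setminus P)\to\mathrm{PSL}_2(\mathbb C)
\]
be the quasi-Fuchsian representation that uniformizes $R$ and the mirror image of $R_0$. Let $\mathcal B$ be the closure of this Bers slice in the space of conjugacy classes of representations. We use the following known results.

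\begin{enumerate}
\item[(K1)] (Bers~\cite{Be}.) The set $\mathcal B$ is compact and consists of discrete faithful representations. The functions $f_\gamma(R)=\tr^2\rho_R(\gamma)$ are bounded and holomorphic on $\T_P$, and they separate points. If $\gamma$ is nontrivial and non-peripheral, then $f_\gamma(R)\ne4$, and the translation length of $\rho_R(\gamma)$ is at most $2\ell_R(\gamma)$.

\item[(K2)] (Brock~\cite{Br}.) Translation length of weighted simple closed curves extends to a jointly continuous function $L(\rho,\lambda)$ of $\rho\in\mathcal B$ and of the measured lamination $\lambda$. If $L(\rho,\lambda)=0$, then no component of $\lambda$ is realizable in the hyperbolic manifold of $\rho$.

\item[(K3)] (Thurston~\cite{Th}, Bonahon~\cite{Bon}.) Suppose that $\rho\in\mathcal B$ has no accidental parabolics, that is, $\tr^2\rho(\gamma)\neq4$ for all nontrivial non-peripheral $\gamma$. Then either $\rho$ is quasi-Fuchsian and all laminations are realizable, or $\rho$ has one degenerate end. In the second case the ending lamination is minimal and filling, and it is the support of every connected unrealizable measured lamination.

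\item[(K4)] (The ending lamination theorem; Minsky~\cite{Min}, Brock--Canary--Minsky~\cite{BCM}.) In the second case of (K3), the point $\rho\in\mathcal B$ is determined by its ending lamination.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t:disc}]
Orientation preserving mapping classes $\sigma$ act holomorphically on $\T_P$. Consider the countably many bounded holomorphic functions on $\HH$
\begin{equation}\label{e:list}
 f_\gamma\circ\sigma\circ\Phi-4,\qquad f_\gamma\circ\sigma\circ\Phi-f_\gamma\circ\Phi .
\end{equation}
By the theorems of Fatou and of F.\ and M.~Riesz, for almost every $t$ each function in this list either vanishes identically or has a nonzero limit along the vertical ray ending at $t$. Fix such a $t$, and let $\lambda$ be pinched at $t$.

For each $\sigma$ let $\rho_\sigma\in\mathcal B$ be a limit point of the sequence $\rho_{\sigma\Phi(t+i/j)}$. By (K1) and the choice of $t$, it has no accidental parabolics. The length inequality in (K1) extends to laminations by continuity, so
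\[
 L(\rho_{\sigma\Phi(t+i/j)},\sigma\lambda)\le 2\ell_{\sigma\Phi(t+i/j)}(\sigma\lambda)=2\ell_{\Phi(t+i/j)}(\lambda)\longrightarrow0 .
\]
By (K2) and (K3), $\rho_\sigma$ has a degenerate end with ending lamination $\sigma(\supp\lambda)$. Taking $\sigma=\mathrm{id}$ gives part~1.

If $\sigma$ preserves $\supp\lambda$, then $\rho_\sigma=\rho_{\mathrm{id}}$ by (K4). For every $\gamma$, the second function in~\eqref{e:list} then has limit zero at $t$, so it vanishes identically. Since the functions $f_\gamma$ separate points, $\sigma\circ\Phi=\Phi$.
\end{proof}

\section{Proof of pinching}\label{s:pinch}
Here we prove Proposition~\ref{p:pinch}. The parameter $t$ is fixed, and $\varphi^s$, $\psi^y$ denote the flows of $X_t$ and $Y$.

\subsection{The transverse derivative}
For $p\notin Z$ define $\xi$ and $\beta$ by
\[
 D\varphi^s(p)\,Y(p)=\xi(s,p)\,Y(\varphi^sp)+\beta(s,p)\,X_t(\varphi^sp).
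\]
Since $D\varphi^s$ preserves $X_t$, we have
\begin{equation}\label{e:xi}
 \xi(s,p)=\det D\varphi^s(p)\,\frac{\omega(X,Y)(p)}{\omega(X,Y)(\varphi^sp)}>0,
\end{equation}
and $\xi$ is a multiplicative cocycle. In bounded time the flow changes $\dist(\cdot,Z)$ by a bounded factor. So the estimates of Section~\ref{s:real} give
\begin{equation}\label{e:bounds}
 \xi,\ \xi^{-1},\ |\beta|\le C_N\qquad\text{for }|s|\le N,\ p\in S\setminus Z.
\end{equation}

\begin{lemma}\label{l:diverge}
For $m$-almost every $p$,
\begin{equation}\label{e:diverge}
 \int_0^{\infty}\frac{ds}{\xi(s,p)}=\int_{-\infty}^0\frac{ds}{\xi(s,p)}=\infty .
\end{equation}
\end{lemma}
\begin{proof}
Almost every point is recurrent and is neither fixed nor periodic. Put $\chi=\int\log\xi(1,\cdot)\,dm$. By recurrence and~\eqref{e:xi}, the Lyapunov exponents of $m$ are $0$, in the direction of $X_t$, and $\chi$. We recall why $\chi=0$.

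Suppose $\chi<0$. Apply Pesin's stable manifold theorem~\cite{Pes} to the $C^2$ diffeomorphism $\varphi^1$. A typical point $p$ is interior to a compact arc $W$, transversal to the flow, such that the diameter of $\varphi^s(W)$ tends to zero. Choose a large $s$ for which $\varphi^sp$ is very close to $p$. Following $\varphi^s$ by the projection along orbits in a flow box at $p$, we get a continuous map $W\to W$. Its fixed point lies on a closed orbit, and the orbit of $p$ is asymptotic to that orbit. As $p$ is recurrent, it is periodic, a contradiction. Reversing time excludes $\chi>0$.

So $\log\xi(1,\cdot)$ has zero mean on almost every ergodic component of $\varphi^1$. Atkinson's theorem~\cite{At} says that the Birkhoff sums of an integrable function with zero mean over an ergodic system return to every neighborhood of zero infinitely often, almost surely. Thus $|\log\xi(n,p)|\le1$ for infinitely many positive and infinitely many negative integers $n$. By~\eqref{e:bounds}, each such $n$ contributes a definite amount to the corresponding integral.
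\end{proof}

\subsection{Hyperbolic length of orbit segments}
For $p\in\supp m\setminus Z$, the orbit segment from $p$ to $\varphi^1p$ avoids $P$. Let $D_b(p)$ be the length of the geodesic on the hyperbolic surface $S_{t+ib}\setminus P$ that is homotopic to this segment with fixed endpoints. It is a continuous function of $p$.

\begin{lemma}\label{l:distance}
There are $b_0,C>0$ such that $D_b\le C$ on $\supp m\setminus Z$ for all $b\le b_0$. If $p$ satisfies~\eqref{e:diverge}, then $D_b(p)\to0$ as $b\to0$.
\end{lemma}
\begin{proof}
For $N\ge2$ consider the square $Q_N=(-N,N)^2$ and the map
\[
 \Psi:Q_N\to S,\qquad \Psi(s,y)=\varphi^s(\psi^{by}p).
\]
Its image avoids $Z$ and lies within distance $O_N(b)$ of $\supp m$. So it avoids $P$ once $b$ is small, uniformly in $p$. We have
\[
 \partial_s\Psi=X_t,\qquad \partial_y\Psi=\xi\cdot bY+b\beta X_t,
\]
where $\xi$ and $\beta$ are evaluated at $(s,\psi^{by}p)$. Thus $\Psi$ is an orientation preserving local diffeomorphism, and the metric with orthonormal frame $X_t,bY$ pulls back to
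\begin{equation}\label{e:metric}
 (ds+b\beta\,dy)^2+\xi^2dy^2 .
\end{equation}
Give $Q_N$ this conformal structure. By~\eqref{e:bounds} it is quasiconformally equivalent to a Euclidean square, so it is conformally a disc. The map $\Psi:Q_N\to S_{t+ib}\setminus P$ is holomorphic.

Let $I=[0,1]\times\{0\}$. By the Schwarz--Pick lemma, $D_b(p)$ is at most the hyperbolic distance in $Q_N$ between the endpoints of $I$. By Gr\"otzsch's modulus theorem~\cite[Ch.~II]{LV}, this distance is at most $G(M)$, where $M$ is the modulus of the annulus $Q_N\setminus I$ and $G$ is a universal decreasing function with $G(M)\to0$ as $M\to\infty$.

Take $N=2$. By~\eqref{e:bounds}, the dilatation of~\eqref{e:metric} is bounded independently of $p$ and of $b\le1$. So $M$ is bounded below, which proves the first claim.

Now fix $p$ and $N$, and let $b\to0$. The metric~\eqref{e:metric} converges uniformly to
\[
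 ds^2+\xi(s,p)^2dy^2=\xi(s,p)^2\,(du^2+dy^2),\qquad u(s)=\int_0^s\frac{ds'}{\xi(s',p)} .
\]
Hence $M$ converges to the modulus of the Euclidean rectangle $(u(-N),u(N))\times(-N,N)$ with the segment $[0,u(1)]\times\{0\}$ removed. Under~\eqref{e:diverge} these rectangles exhaust the plane as $N\to\infty$, while the segment does not change. So the moduli tend to infinity, which proves the second claim.
\end{proof}

\subsection{Construction of the lamination}
By the two lemmas and bounded convergence,
\[
 \eps_j:=\int D_{1/j}\,dm\longrightarrow0 .
\]
Choose a recurrent non-periodic point $p\in\supp m\setminus Z$ for which Birkhoff's theorem holds for all continuous functions on $S$ and for all $D_{1/j}$ with $j\ge1/b_0$. Take a short transversal through $p$. Let $T_k\to\infty$ be the times at which the orbit of $p$ returns to this transversal closer to $p$ than ever before. Closing the orbit segment of duration $T_k$ along the transversal gives a simple closed curve $\gamma_k$.

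A recurrent orbit that is neither fixed nor closed meets a simple closed transversal $\Gamma$ \cite[Ch.~4, \S2]{PM}. We may take $\Gamma$ disjoint from $P\cup\{p\}$. A flow neighborhood of $\Gamma$ has positive measure, and all crossings of $\Gamma$ have the same sign. So there is $c>0$ such that, for large $k$, the algebraic intersection number satisfies
\begin{equation}\label{e:nonzero}
 |\gamma_k\cdot\Gamma|\ge cT_k .
\end{equation}
In particular, $\gamma_k$ and $\Gamma$ are essential and non-peripheral in $S\setminus P$.

Write $\ell_j$ for length on $\Phi_P(t+i/j)$. Given $s_0\in[0,1)$, cut the orbit segment at the times $s_0,s_0+1,\dots$ and replace each piece of duration one by a geodesic. The rest of $\gamma_k$ is a path of bounded Riemannian length in a fixed compact subset of $S\setminus P$. It is homotopic to a geodesic of length at most a constant $C_j$ independent of $k$ and $s_0$. Averaging over $s_0$ gives
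\[
 \ell_j(\gamma_k)\le\int_0^{T_k}D_{1/j}(\varphi^sp)\,ds+C_j,
 \qquad\text{so}\qquad
 \limsup_{k\to\infty}\frac{\ell_j(\gamma_k)}{T_k}\le\eps_j .
\]
Measured laminations of bounded length on a fixed surface form a compact set. So a subsequence of $\gamma_k/T_k$ converges to some $\lambda$. By~\eqref{e:nonzero}, $i(\lambda,\Gamma)\ge c$, and hence $\lambda\ne0$. By continuity of length, $\ell_j(\lambda)\le\eps_j\to0$. This proves Proposition~\ref{p:pinch}. \qed

\section{Existence of aperiodic measures}\label{s:measure}
It remains to prove part~2 of Proposition~\ref{p:real}. In this section a \emph{recurrent orbit} is a forward recurrent orbit that is neither a point nor closed. Lengths are measured in the fixed Riemannian metric.

\subsection{Recurrence is slow for almost every parameter}
We cover the parameters with fast recurrence by polynomially many exponentially short intervals. A covering of this kind is used for circle maps with flat spots by Levi and Okunev~\cite[\S4]{LO}, building on~\cite{Ve}. Here the intervals are indexed by homology classes.

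\begin{lemma}\label{l:slow}
Let $\Sigma\subset S\setminus Z$ be an embedded compact arc of an orbit of $Y$. For almost every $t$ there is $n_0$ such that the following holds for all $n\ge n_0$. A segment of length at most $n^3$ of a recurrent orbit of $X_t$ meets any subarc of $\Sigma$ of length $2^{-n}$ at most twice.
\end{lemma}
\begin{proof}
Restrict $t$ to a compact interval, and let $B_n$ be the set of parameters for which the statement fails at $n$. We show that $B_n$ is covered by $O(n^{6g})$ intervals of length $O(2^{-n})$. The Borel--Cantelli lemma then finishes the proof.

\medskip\noindent\emph{A loop for each $t\in B_n$.}
Take three points at which a recurrent orbit violates the statement. Let $p,q$ be the outer two on $\Sigma$, with $q$ later than $p$ on the orbit. Let $c_t$ be the loop that follows the orbit from $p$ to $q$ and returns along $\Sigma$. Its length is at most $n^3+1$, so there are $O(n^{6g})$ possibilities for its class in $H_1(S;\mathbb Z)$. The middle point is recurrent, so the orbit crosses the open arc $(p,q)\subset\Sigma$ at arbitrarily late times.

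The orbit arrives at $q$ through a flow box of fixed duration that ends on $\Sigma$. Replace this last passage and the closing arc by the segment, straight in flow box coordinates, from the entry point to $p$. We get a piecewise $C^1$ loop $\tilde c_t$ homotopic to $c_t$. For large $n$, each of its tangent vectors is a positive multiple of some $X_{t'}$ with $|t'-t|\le\delta_n=C2^{-n}$. By~\eqref{e:sign}, the orbits of $X_{t''}$ cross $\tilde c_t$ only positively if $t''>t+\delta_n$, and only negatively if $t''<t-\delta_n$.

\medskip\noindent\emph{Each class accounts for at most two intervals.}
Suppose that $t_1<t_2<t_3$ in $B_n$ give the same class $h$, and that both gaps exceed $\delta_n$. On the orbit chosen for $t_2$ take a point $x$ that comes after $q$ and does not lie on $\Sigma$, $\tilde c_{t_1}$ or $\tilde c_{t_3}$. Then $x\notin c_{t_2}$ as well. Follow the orbit from $x$ to a very late return near $x$, and close it by a short arc that misses all three loops. Call the resulting loop $a$.

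Computing with $\tilde c_{t_1}$ gives $h\cdot a\ge0$, and computing with $\tilde c_{t_3}$ gives $h\cdot a\le0$. On the other hand, $a$ meets $c_{t_2}$ only in the open arc $(p,q)$. It does so at least once, and always with the same sign. Thus $h\cdot a\ne0$, a contradiction.

Hence the parameters giving any one class are covered by two intervals of length $2\delta_n$.
\end{proof}

\subsection{Proof of part 2 of Proposition~\ref{p:real}}
Choose a countable family $\mathcal S$ of arcs as in Lemma~\ref{l:slow}, consisting of arbitrarily short arcs of rational length centered at a dense set of points. Let $t$ satisfy part~1 of the proposition. Let it also satisfy Lemma~\ref{l:slow} for all $\Sigma\in\mathcal S$, both for our pencil and for the monotone pencil $-X-tY$.

A field as in part~1 with no nontrivial recurrence in either time direction is Morse--Smale \cite[Ch.~4, \S2]{PM}. So if $X_t$ is not Morse--Smale, we may assume, reversing time if necessary, that it has a recurrent orbit $x(s)$. Let $L_T$ be the length of $x([0,T])$; then $L_T\to\infty$. Put
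\[
 \nu_T=\frac1{L_T}\int_0^T\delta_{x(s)}\,ds .
\]
Since $\int|X_t|\,d\nu_T=1$, a sequence of these measures with $T\to\infty$ converges vaguely on $S\setminus Z$ to an invariant Radon measure $\nu$.

\medskip\noindent\textbf{Orbits have zero mass.}
In a flow box over the interior of $\Sigma\in\mathcal S$, the measure $\nu$ is the product of time with a measure $\mu$ on $\Sigma$. By Lemma~\ref{l:slow}, $x([0,T])$ meets an open subarc $J$ of length $2^{-n}$ at most $2(L_T/n^3+1)$ times. Therefore
\begin{equation}\label{e:transverse}
 \mu(J)\le 2n^{-3}\qquad(n\ge n_0).
\end{equation}
So $\mu$ has no atoms. Every orbit in $S\setminus Z$ crosses the interior of an arc of $\mathcal S$, and hence has zero mass.

\medskip\noindent\textbf{The measure is nonzero.}
A recurrent orbit stays away from sinks and sources. Near each saddle take coordinates in which the local invariant manifolds are the axes, and take two small boxes $U'\Subset U$ around the saddle. Both coordinates are monotone along orbits in $U$, so each passage through $U$ has bounded length. A passage that enters $U'$ has length bounded below in $U\setminus U'$. Thus a fixed fraction of $L_T$ lies in a fixed compact subset of $S\setminus Z$, and $\nu\ne0$.

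\medskip\noindent\textbf{The measure is finite.}
At each saddle choose arcs of $\mathcal S$ crossing the two local stable separatrices. Every point close to the saddle, except on its unstable manifold, lies on a passage that starts on one of these arcs. A passage starting at distance between $2^{-n-1}$ and $2^{-n}$ from the separatrix spends time $O(n)$ in $U$. Separatrices have zero mass. So by~\eqref{e:transverse}, a small punctured neighborhood of the saddle has mass at most $C\sum_n n\cdot n^{-3}<\infty$.

\medskip
Closed orbits are hyperbolic, so there are countably many of them, and their union has zero mass. Almost every ergodic component of $\nu/\nu(S\setminus Z)$ is therefore aperiodic. \qed

\begin{appendices}
\section{Hyperbolicity and saddle connections}\label{a:KS}
We check part~1 of Proposition~\ref{p:real}.

\medskip\noindent\textbf{Zeros.}
Let $A$ and $B$ be the linearizations of $X$ and $Y$ at a point of $Z$. The matrix $A+tB$ is always invertible, so its determinant has constant sign. If this sign is negative, the zero is a hyperbolic saddle. Otherwise it is hyperbolic unless $\tr(A+tB)=0$.

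This equation has at most one solution, because $A$ and $B$ cannot both be traceless. Indeed, if $\tr A=0$ and $\det A>0$, then $A$ is a multiple of the rotation through $\pi/2$ in suitable linear coordinates. By~\eqref{e:monotone} the quadratic form $\omega(Av,Bv)$ is definite. Hence so is $\langle v,Bv\rangle$, and $\tr B\ne0$.

\medskip\noindent\textbf{Closed orbits.}
Let $v(s)$ be the derivative with respect to $t$ of a family of orbits. The function $w=\omega(X_t,v)$ satisfies
\begin{equation}\label{e:variation}
 \dot w=(\Div X_t)\,w+\omega(X,Y).
\end{equation}
The last term is positive, so every Poincar\'e map $F(x,t)$ has $\partial_tF\ne0$. The solutions of $F(x,t)=x$ are therefore locally a $C^1$ graph $t=\theta(x)$. The closed orbit through $x$ is non-hyperbolic exactly when $\theta'(x)=0$. Countably many such graphs account for all closed orbits of the pencil, and their critical values form a null set by Sard's theorem.

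\medskip\noindent\textbf{Connections.}
Suppose that $x(s)$ is a saddle connection of $X_t$. The splitting of the two separatrices on a transversal is a $C^1$ function of the parameter. By~\eqref{e:variation}, its derivative is a nonzero multiple of the Melnikov integral
\[
 \int_{-\infty}^\infty\exp\Big(-\int_0^s\Div X_t(x(s'))\,ds'\Big)\,\omega(X,Y)(x(s))\,ds>0 .
\]
So each parameter with a connection is an isolated zero of one of countably many local splitting functions. There are only countably many such parameters. \qed
\end{appendices}

\end{document}
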